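\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\QQ}{\mathbf{Q}_{Q}(\mathbb{R}^{n})}

\begin{document}
\title[The optimal H\"older exponent]
{The optimal H\"older exponent of weakly stationary-harmonic multiple-valued functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 49Q20; Secondary 35B65, 31A05}
\keywords{Multiple-valued functions, weakly stationary-harmonic, optimal H\"older exponent, frequency function}

\begin{abstract}
A $\QQ$-valued function on a domain in $\R^m$ is weakly stationary-harmonic if it is critical for the Dirichlet integral under domain-variations and range-variations. Such functions are known to be H\"older continuous with an unspecified exponent. We prove that for $m=2$ they are locally of class $C^{0,1/Q}$, which is optimal. The same holds in every dimension when $Q=2$. We then show that the exponent $1/Q$ fails whenever $m\ge3$ and $Q\ge7$, and that for $m=3$ the optimal exponent is comparable to $1/(Q^2\log Q)$.
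\end{abstract}

\maketitle

\section{Introduction}

Almgren \cite{Alm00} introduced multiple-valued functions as the linear model for mass-minimizing currents near points of higher multiplicity. A basic fact of his theory is that a Dirichlet-minimizing $\QQ$-valued function on an open subset of $\R^m$ is locally H\"older continuous. When $m=2$ the exponent can be taken to be $1/Q$, and the $Q$-th root of a complex variable shows that this cannot be improved; see De Lellis and Spadaro \cite[Theorem 0.9]{DS11}. The proofs rest on comparison with competitors.

No competitors are available for critical points. Lin \cite{Lin14} proved that weakly stationary-harmonic functions are continuous when $m=2$. Bouafia, De Pauw and Wang \cite{BDW15} proved vanishing mean oscillation in all dimensions. Hirsch and Spolaor \cite{HS24} improved Lin's theorem to H\"older continuity, and Lee \cite{Lee26} recently obtained H\"older continuity for $m\ge3$. Neither exponent is explicit: the first comes from a non-sharp higher integrability estimate, the second from an argument by contradiction. For results under stronger a priori hypotheses, see Luchese \cite{Luc26}.

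In this article we study the optimal exponent $\alpha(m,Q)$. The natural guess is that it equals $1/Q$ and is attained. Theorem \ref{thm:main} proves this when $m=2$ or $Q=2$, and disproves it when $m\ge3$ and $Q\ge7$. It also shows that
\[
\frac{c}{Q^2\log Q}\le\alpha(3,Q)\le\frac{C}{Q^2\log Q}
\]
with absolute constants, and that the exponent is smaller still in dimensions $m\ge5$ when $Q$ is large.

The proof has three parts. In the first, we bound the total amount by which the frequency of a planar function can stay below $1/Q$ (Lemma \ref{lem:key}). Blow-up arguments alone would only reach exponents below $1/Q$. We use instead the subharmonic sums of the $k$ largest values, and compare their Riesz measures with measures carried by a ray. This is in the spirit of the classical $\cos\pi\rho$ theorem, see \cite{Kj63}. The use of these sums, and the induction over families of functions in Proposition \ref{prop:decay}, are as in Lee \cite[Sections 2 and 7]{Lee26}.

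In the second part we bound from below the degree of a homogeneous function on $\R^3$. Stationarity makes its restriction to the sphere nearly conformal, and a linear inequality with a logarithmic loss (Lemma \ref{lem:aniso}) then controls the energy.

In the third part we construct examples. We join $Q$ spheres into a closed chain along short slits which tile the equator. The chain accounts for a factor $Q^{-2}$ in the first eigenvalue, and the shortness of the slits for the logarithm. The forces on the ends of neighboring slits cancel by symmetry. Symmetry was used to control branch points of two-valued eigenfunctions by Taubes and Wu \cite{TW20}; the underlying principle is that of Palais \cite{Pa79}.

Our positive results for $m\ge3$ use the theorem of the preprint \cite{Lee26}. The planar theorem and the examples do not. We do not determine the order of $\alpha(m,Q)$ in $Q$ for $m\ge4$, nor whether $\alpha(m,Q)=1/Q$ for $m\ge3$ and $3\le Q\le6$. We do not claim that our examples are minimizing.

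\section{Preliminaries}

We use the notation of \cite{Alm00,Lin14} and the calculus of \cite{DS11}. Thus $\QQ$ is the space of sums $\sum_{i=1}^Q[\![p_i]\!]$ of Dirac measures, $\mathcal G$ is its metric, $\mathcal Y_2(\Omega,\QQ)$ is the Sobolev space, and $\U_r(x)$ is an open ball, with $\U_r=\U_r(0)$. For $f=\sum_i[\![f_i]\!]$ we put $|f|^2=\sum_i|f_i|^2$ and $Dir(f;\Omega)=\int_\Omega|Df|^2$. The \emph{average} of $f$ is $Q^{-1}\sum_if_i$. Throughout, $Q\ge2$ and $m\ge2$.

Listing each coordinate of the values of $f$ in nonincreasing order gives Almgren's map $U=\boldsymbol\xi_0\circ f\in W^{1,2}(\Omega,\R^{nQ})$. It satisfies, almost everywhere,
\begin{equation}\label{eq:sort}
|U|=|f|,\qquad \partial_jU\cdot\partial_kU=\sum_i\partial_jf_i\cdot\partial_kf_i ;
\end{equation}
see \cite[Section 2.1]{Lee26}. Set $T(f)_{jk}=|DU|^2\delta_{jk}-2\,\partial_jU\cdot\partial_kU$.

\begin{definition}
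A function $f\in\mathcal Y_2(\Omega,\QQ)$ is \emph{weakly harmonic} if
\begin{equation}\label{eq:outer}
\int_\Omega\sum_iDf_i:D\big[\psi(x,f_i(x))\big]\,dx=0\qquad\text{for all }\psi\in C_c^\infty(\Omega\times\R^n,\R^n).
\end{equation}
It is \emph{weakly stationary-harmonic}, or briefly \emph{stationary}, if in addition
\begin{equation}\label{eq:inner}
\int_\Omega T(f):DX\,dx=0\qquad\text{for all }X\in C_c^\infty(\Omega,\R^m).
\end{equation}
\end{definition}

These are the Euler--Lagrange equations for the range-variations and domain-variations of \cite{Lin14}; see \cite[Proposition 3.1]{DS11}. By a cut-off argument, \eqref{eq:outer} extends to fields $\psi(x,y)$ with bounded $D_y\psi$ and with $\psi$, $D_x\psi$ of linear growth in $y$. The average of a weakly harmonic function is harmonic, and subtracting it preserves \eqref{eq:outer} \cite[Lemma 2.1]{HS24}.

We quote two results. The first is \cite[Corollary 1.4]{HS24}, combined with Caccioppoli's inequality, for $m=2$, and \cite[Theorem 1.1]{Lee26} for $m\ge3$. The second is contained in \cite[Theorem 1.7]{HS24}.

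\begin{theoremA}
There are $\gamma>0$ and $C$, depending only on $m,n,Q$, such that every stationary $f$ on $\U_1$ has a continuous representative with $[f]_{C^{0,\gamma}(\U_{1/2})}\le C\|f\|_{L^2(\U_1)}$.
\end{theoremA}

\begin{theoremB}
A uniform limit of equicontinuous weakly harmonic functions with bounded Dirichlet integrals on a ball is weakly harmonic.
\end{theoremB}

We always work with the continuous representative. Finally we recall Almgren's frequency. Write $x=e^t\omega$ with $\omega\in\Sp^{m-1}$, and put
\[
H(t)=\int_{\Sp^{m-1}}|f(e^t\omega)|^2d\omega,\qquad E(t)=e^{(2-m)t}Dir(f;\U_{e^t}),\qquad I=\frac EH .
\]
For stationary $f$, the computations of \cite[Proposition 3.2, Theorem 3.15]{DS11}, which use only \eqref{eq:outer} and \eqref{eq:inner}, give
\begin{equation}\label{eq:freq}
H'=2E,\qquad E'\ge0,\qquad I'=\frac2H\int_{\Sp^{m-1}}|\partial_tU-IU|^2d\omega .
\end{equation}
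So $(\log H)'=2I$ is nondecreasing, and $H(t)>0$ implies $H(s)>0$ for $s<t$. If $I\equiv\rho$, then $f$ is homogeneous of degree $\rho$.

\section{The optimal exponent}

\begin{definition}
Let $\alpha(m,Q)$ be the supremum of those $\beta\in(0,1]$ such that, for every $n$, every stationary $\QQ$-valued function on an open subset of $\R^m$ is locally of class $C^{0,\beta}$.
\end{definition}

Adding a dummy variable or a zero sheet shows that $\alpha(m,Q)$ is nonincreasing in $m$ and in $Q$. The function $z\mapsto\sum_{w^Q=z}[\![w]\!]$ gives $\alpha(m,Q)\le1/Q$. We say that \emph{the H\"older estimate holds with exponent $\beta$} if every stationary $f\in\mathcal Y_2(\U_1,\QQ)$ satisfies
\begin{equation}\label{eq:holder}
\mathcal G(f(x),f(y))\le C(m,n,Q,\beta)\,|x-y|^\beta\,Dir(f;\U_1)^{1/2}\qquad\text{for }x,y\in\U_{1/2}.
\end{equation}

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item[(a)] If $m=2$ or $Q=2$, the H\"older estimate holds with exponent $1/Q$. In particular $\alpha(m,Q)=1/Q$.
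\item[(b)] There are absolute constants $c,C>0$ such that
\[
\frac c{Q^2\log Q}\le\alpha(3,Q)\le\frac C{Q^2\log Q}.
\]
\item[(c)] If $m\ge3$ and $Q\ge7$, then $\alpha(m,Q)<1/Q$. If $d\ge2$ is an integer and $m\ge2d+1$, then $\alpha(m,Q)\le C(d)\,Q^{-3+1/d}$.
\item[(d)] For all $m$ and $Q$, the number $\alpha(m,Q)$ is the infimum of the positive degrees of nonzero homogeneous stationary $Q$-valued functions on $\R^m$. The H\"older estimate holds with every exponent $\beta<\alpha(m,Q)$.
\end{enumerate}
\end{theorem}

\subsection{The range-variations}

Fix a coordinate vector $\ell$ of $\R^n$. Let $u_1\ge\dots\ge u_Q$ be the numbers $f_i\cdot\ell$, and put $S_k=u_1+\dots+u_k$ and $S_0=0$. The next lemma is the continuous case of \cite[Lemma 2.1]{Lee26}.

\begin{lemma}\label{lem:sub}
If $f$ is continuous and weakly harmonic, then each $S_k$ is subharmonic. For $k<Q$ it is harmonic on $\{u_k>u_{k+1}\}$.
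\end{lemma}

\begin{proof}
Fix $x_0$ and group the indices $i$ according to the value of $u_i(x_0)$. The groups stay separated near $x_0$. Take $\psi=\eta(x)\zeta(y\cdot\ell)\ell$ in \eqref{eq:outer}, with $\zeta=1$ near one of these values and $\zeta=0$ near the others. It follows that the sum over each group is harmonic near $x_0$, which gives the second claim.

In a group of $q$ indices, the $j$ largest values add up to at least $j/q$ times the sum over the group, with equality at $x_0$. So $S_k$ is touched from below at every point by a harmonic function, and hence is subharmonic.
\end{proof}

\begin{lemma}\label{lem:cpt}
Let $f_j$ be stationary $\QQ$-valued functions on balls exhausting $\R^m$. Suppose that $H_j(0)=1$ and that $I_j(t)\to\rho\in(0,\infty)$ for every $t$. Then a subsequence converges locally uniformly to a nonzero stationary function which is homogeneous of degree $\rho$.
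\end{lemma}

\begin{proof}
By \eqref{eq:freq}, the $L^2$ norms and energies are locally bounded. By Theorems A and B, a subsequence converges locally uniformly to a weakly harmonic $f$. By Lemma \ref{lem:sub}, the components of $U_j$ and $U$ are differences of locally uniformly bounded subharmonic functions. So their Laplacians are measures of locally bounded mass. For any cut-off function $\eta$,
\[
\int\eta|D(U_j-U)|^2=-\int\eta\,(U_j-U)\cdot\Delta(U_j-U)-\int(U_j-U)\cdot D(U_j-U)\,D\eta ,
\]
and the right side tends to $0$. Hence $f$ satisfies \eqref{eq:inner}, and has $H(0)=1$ and $I\equiv\rho$.
\end{proof}

\subsection{The domain-variations}

We now reduce the H\"older estimate to a statement about the frequency. From here on, a function on a closed ball is understood to be defined on a neighborhood of it.

\begin{proposition}\label{prop:decay}
Fix $m,n,Q$ and $0<\beta\le1$. Suppose that for every $\varepsilon>0$ there is $K<\infty$ such that every nonzero stationary function on $\overline\U_1$ with zero average satisfies
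\begin{equation}\label{eq:linger}
\int_{\{t<0\,:\,I(t)\ge\varepsilon\}}(\beta-I)_+\,dt\le K .
\end{equation}
Then the H\"older estimate holds with exponent $\beta$.
\end{proposition}

\begin{proof}
By Morrey's lemma, applied after translating and rescaling, it suffices to prove
\begin{equation}\label{eq:decay}
E(t)\le Ce^{2\beta t}E(0)\qquad(t\le0)
\end{equation}
for stationary $f$ on $\overline\U_1$. We prove this for stationary sums $f=f^1+\dots+f^k$, where each $f^l$ is a continuous weakly harmonic $Q_l$-valued function and $\sum Q_l=Q$. We use downward induction on $k$. The case $k=Q$ concerns harmonic functions and is classical.

Let $k<Q$. Subtract from each $f^l$ its average $h^l$, call the result $F^l$, and put $F=\sum F^l$. Then $T(f)=T(F)+\sum Q_lT(h^l)$, and the energy splits in the same way. So $F$ is stationary, and it suffices to prove \eqref{eq:decay} for $F$. We may assume $F\ne0$.

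Let $\varepsilon$ be small. Let $t_1\in[-\infty,0]$ be the infimum of those $t\le0$ with $I(t)\ge\varepsilon$, or $0$ if there are none. For $t_1\le t\le0$, \eqref{eq:freq} and \eqref{eq:linger} give
\[
E(t)=I(t)H(t)\le I(0)H(0)\exp\Big(-2\int_t^0I\Big)\le e^{2K}e^{2\beta t}E(0).
\]
If $t_1$ is finite, rescale so that $t_1=0$ and $H(0)=1$. Then $E(0)\le\varepsilon$ and $H(-\log2)\ge4^{-\varepsilon}$. By Theorem A and the Arzel\`a--Ascoli theorem, the oscillation of $F$ on $\U_{1/2}$ is at most some $\delta=\delta(\varepsilon)$, with $\delta\to0$ as $\varepsilon\to0$. Hence $|F(0)|\ge c(m)$. As each $F^l$ has zero average, some $F^l(0)$ has two values at distance at least $c(m)/\sqrt Q$.

On $\U_{1/2}$, all values of $F$ lie in the closed $\delta$-neighborhood of $\operatorname{spt}F(0)$. The components of this set have diameter at most $2Q\delta$. Fix $\varepsilon=\varepsilon(m,n,Q)$ so that $2Q\delta<c(m)/\sqrt Q$. Then $F^l$ splits on $\U_{1/2}$ into two continuous functions with values in disjoint compact sets. Both are weakly harmonic, since $\psi$ can be cut off in the range. The induction hypothesis applies on $\overline\U_{1/4}$, and with $E'\ge0$ it gives \eqref{eq:decay} for $t\le t_1$.
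\end{proof}

\subsection{The frequency in dimension two}

\begin{lemma}[Key Lemma]\label{lem:key}
Let $m=2$, and let $f$ be a nonzero stationary function on $\overline\U_1$ with zero average. Then
\[
\int_{-\infty}^0I^2\,\Big(\frac1Q-I\Big)_+dt\le C(n,Q).
\]
\end{lemma}

\begin{proof}
Write $\alpha=1/Q\le1/2$ and $z=e^{t+i\theta}$. Since $I$ is nondecreasing, we may rescale so that $f$ is defined for $t\le1$, with $I\le\alpha$ there and $H(0)=1$. All constants depend only on $n$ and $Q$.

\smallskip
\textbf{Step 1: The weight and the potentials.}
Let $I_*=I$ for $t\le0$ and $I_*=\alpha$ for $t>0$. Let $\rho$ be a mollification of $I_*$ at unit scale, and put $\varphi(t)=\int_0^t\rho$. Since $I_*$ is monotone, we have $0\le\rho\le\alpha$ and $\int|\rho-I_*|\le C$. Consequently $H$ is comparable to $e^{2\varphi}$ on $t\le0$.

For $L>2$, take a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $[-L,-2]$ and supported in $[-L-1,-1]$. We choose it so that
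\[
v:=\sum_{j=1}^5\big(|\rho^{(j)}|+|\chi^{(j)}|\big)\qquad\text{satisfies}\qquad v\le C,\quad\int v\le C .
\]
Put $p=\chi e^{-\varphi}$ and $w=p^2$. Below, $O(1)$ is uniform in $L$. By \eqref{eq:freq},
\begin{equation}\label{eq:P}
\int_{-\infty}^0\!\int e^{-2\varphi}|\partial_tU-\rho U|^2d\theta\,dt\le C\int_{-\infty}^0\big(I'+|I-\rho|^2\big)dt\le C .
\end{equation}

Fix a coordinate of $\R^n$. As the average is zero, $S_0=S_Q=0$ and $0\le S_k\le C|f|$. Let $\mu_k$ be the restriction of $\Delta S_k/2\pi$ to $\U_1$. Its mass is at most $C$, and by Jensen's formula $\int\log(1/|a|)\,d\mu_k\le C$. Define
\[
V_k(z)=S_k(0)+\int\log|1-z/a|\,d\mu_k(a).
\]
The difference $h=S_k-V_k$ is harmonic in $\U_1$, bounded in $L^1$, and zero at the origin. Hence
\begin{equation}\label{eq:h}
|h|+|\partial_th|\le Ce^t\qquad(t\le-1).
\end{equation}

Let $N_k(t)$ be the mean of $V_k$ on $|z|=e^t$. It is the mean of $S_k$ for $t\le0$ and is affine for $t\ge0$. The measure $N_k''$ is the image of $\mu_k$ under $a\mapsto\log|a|$. We have $0\le N_k\le Ce^\varphi$, and by convexity $0\le N_k'\le Ce^\varphi$. Put $\nu_k=e^{-\varphi}N_k$. By \eqref{eq:P} for $t\le0$, and directly for $t>0$,
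\begin{equation}\label{eq:nu}
0\le\nu_k\le C,\qquad\int_\R|\nu_k'|^2dt\le C .
\end{equation}

By Lemma \ref{lem:sub}, the function $2S_k-S_{k-1}-S_{k+1}=u_k-u_{k+1}$ vanishes on $\operatorname{spt}\mu_k$. Since $\varphi(t)\ge\alpha t$ for $t\le0$, we have $\int w|z|\,d\mu_k\le C\sum_{j\le0}e^{j-\varphi(j)}\le C$. Thus \eqref{eq:h} gives
\begin{equation}\label{eq:contact}
\sum_{k=1}^{Q-1}\int w\,(2V_k-V_{k-1}-V_{k+1})\,d\mu_k=O(1).
\end{equation}

\smallskip
\textbf{Step 2: Comparison with measures on a ray.}
Let $b(x)=e^x/(1+e^x)^2$, the second derivative of $\log(1+e^x)$. The inequality $|1-z/a|\le1+|z|/|a|$ gives $V_l(z)\le(b*N_l)(t)$. Therefore
\begin{equation}\label{eq:cross}
\begin{gathered}
\int wV_l\,d\mu_k\le\iint K^+(s,t)N_l(s)N_k(t)\,ds\,dt,\\
K^+(s,t):=\partial_t^2\big(w(t)b(t-s)\big).
\end{gathered}
\end{equation}

For the terms with $l=k$ we need a lower bound. Drop the index $k$. Integration by parts gives
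\[
2\pi\int wV\,d\mu=\iint\Big[w\,(V_t^2-V_\theta^2)-2\big((pV)_t\big)^2+(p'^2-pp'')V^2\Big]d\theta\,dt .
\]
Here $p'^2-pp''=e^{-2\varphi}(\chi'^2-\chi\chi''+\chi^2\rho')$. So the last two terms contribute $O(1)$, by \eqref{eq:P} and \eqref{eq:h}.

Next, $V_t-iV_\theta=\int\frac z{z-a}\,d\mu(a)$. If $|a|\le|a'|$, the mean of $z^2/((z-a)(z-a'))$ on $|z|=r$ equals $1$ for $r>|a'|$, equals $a/(a-a')$ for $|a|<r<|a'|$, and equals $0$ for $r<|a|$. Moreover
\[
\operatorname{Re}\frac a{a-a'}\ge\frac{|a|}{|a|-|a'|}\qquad\text{when }|a|<|a'| .
\]
Fubini's theorem applies because $\mu$ has finite logarithmic energy. With $\Omega(t)=\int_t^\infty w$ we obtain
\[
\frac1{2\pi}\iint w\,(V_t^2-V_\theta^2)\ge\iint\kappa\,dN''\,dN'',\qquad
\kappa(s,t)=\frac{e^s\Omega(s)-e^t\Omega(t)}{e^s-e^t}.
\]
On the diagonal we have used $\kappa(s,s)=\Omega(s)-w(s)\le\Omega(s)$. We integrate by parts twice in each variable. There are no boundary terms: $N$ is bounded and $N'\to0$ at $-\infty$, $N$ is affine at $+\infty$, and $\kappa$ converges exponentially as either variable tends to $\pm\infty$, with limit $0$ at $+\infty$. Hence
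\begin{equation}\label{eq:self}
\int wV_k\,d\mu_k\ge\iint K^0(s,t)N_k(s)N_k(t)\,ds\,dt-C,\qquad K^0:=\partial_s^2\partial_t^2\kappa .
\end{equation}

\smallskip
\textbf{Step 3: Freezing the frequency.}
For $0<\vartheta<1$ put $\tau=\log(\vartheta e^s+(1-\vartheta)e^t)$ and $y=\vartheta e^{s-\tau}\in(0,1)$. Then
\[
\kappa=\int_0^1(\Omega-w)(\tau)\,d\vartheta,\qquad\partial_s\tau=y,\quad\partial_t\tau=1-y,\quad\partial_sy=-\partial_ty=y(1-y).
\]
So $\partial_s\partial_t\kappa=\int_0^1y(1-y)(w-w'')(\tau)\,d\vartheta$, and there are fixed polynomials $q_j$ with
\[
K^0(s,t)=\int_0^1y(1-y)\sum_{j=0}^4q_j(y)\,w^{(j)}(\tau)\,d\vartheta .
\]
With $x=s-t$ we have $\int_0^1y(1-y)\,d\vartheta\le(1+|x|)e^{-|x|}$. Thus both $K^0$ and $K^+$ are integrals of the values $w^{(j)}(\tau)$, for $j\le4$ and $\tau$ between $s$ and $t$, against translation-invariant weights of total mass at most $C(1+|x|)e^{-|x|}$.

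Let $K$ be either kernel and put $\mathbf k(s,t)=e^{\varphi(s)+\varphi(t)}K(s,t)$. For a constant $\varrho\in[0,\alpha]$, let $\mathbf k_\varrho(x)$ be the same expression formed with $\varphi(t)=\varrho t$ and $w(t)=e^{-2\varrho t}$. Write $J$ for the interval between $s$ and $t$. For $\tau\in J$,
\begin{align*}
e^{2\varphi(\tau)}w^{(j)}(\tau)&=\chi(t)^2(-2\rho(t))^j+O\Big(v(t)+\int_Jv\Big),\\
\varphi(s)+\varphi(t)-2\varphi(\tau)&=\rho(t)(s+t-2\tau)+O\Big(|x|\int_Jv\Big).
\end{align*}
In the second line, both the left side and the main term are at most $|x|/2$. It follows that
\begin{equation}\label{eq:freeze}
\begin{gathered}
|\mathbf k(s,t)|\le Ce^{-|x|/3},\\
\big|\mathbf k(s,t)-\chi(t)^2\mathbf k_{\rho(t)}(x)\big|\le Ce^{-|x|/3}\Big(v(t)+\int_Jv\Big).
\end{gathered}
\end{equation}
The last expression has integral $O(1)$ over $\R^2$. The same bound holds with $\chi$, $\rho$ and $v$ evaluated at $s$ instead of $t$.

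Now use the identity
\[
\nu_k(s)\nu_l(t)+\nu_l(s)\nu_k(t)=(\nu_k\nu_l)(s)+(\nu_k\nu_l)(t)-\big(\nu_k(s)-\nu_k(t)\big)\big(\nu_l(s)-\nu_l(t)\big).
\]
By \eqref{eq:nu}, the last product has integral $O(1)$ against $\mathbf k$. With $c(\varrho)=\int\mathbf k_\varrho$, \eqref{eq:freeze} then yields
\begin{equation}\label{eq:bilinear}
\iint K(s,t)\big(N_k(s)N_l(t)+N_l(s)N_k(t)\big)\,ds\,dt=2\int\chi^2c(\rho)\,\nu_k\nu_l\,dt+O(1).
\end{equation}

We compute $c=c^+$ and $c=c^0$ for $\varrho>0$; both vanish at $\varrho=0$ by continuity. First,
\[
c^+(\varrho)=\varrho^2\int e^{\varrho x}b(x)\,dx=\frac{\pi\varrho^3}{\sin\pi\varrho}.
\]
Second, for $w=e^{-2\varrho t}$ we have $\kappa=e^{-\varrho(s+t)}g(x)$ with
\[
g(x)=\frac{\sinh((\frac12-\varrho)x)}{2\varrho\sinh(x/2)}.
\]
So $\mathbf k_\varrho=(\partial_x^2-\varrho^2)^2g$, and
\[
c^0(\varrho)=\varrho^4\int g=\pi\varrho^3\cot\pi\varrho=c^+(\varrho)\cos\pi\varrho .
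\]

\smallskip
\textbf{Step 4: Conclusion.}
Inserting \eqref{eq:cross}, \eqref{eq:self} and \eqref{eq:bilinear} into \eqref{eq:contact} gives
\[
\int\chi^2\,\frac{\pi\rho^3}{\sin\pi\rho}\Big(\cos(\pi\rho)\sum_{k=1}^{Q-1}\nu_k^2-\sum_{k=1}^{Q-2}\nu_k\nu_{k+1}\Big)dt\le C .
\]
The largest adjacency eigenvalue of a path with $Q-1$ vertices is $2\cos(\pi/Q)$. So the bracket is at least $(\cos\pi\rho-\cos\pi\alpha)\sum\nu_k^2$, and hence
\[
\int\chi^2\rho^2(\alpha-\rho)\,\nu_1^2\,dt\le C .
\]

We sum this over the $n$ coordinates. Since the average is zero, $|u_i|\le(Q-1)S_1$. Since $S_1\ge0$ is subharmonic, $S_1\le3N_1(t)$ on $|z|\le e^t/2$. Also $H(t-\log2)\ge H(t)/2$, because $I\le1/2$. Therefore the sum of the $n$ quantities $\nu_1(t)^2$ is at least $c>0$ for $t\le0$. Letting $L\to\infty$ and using $\int|\rho-I_*|\le C$ completes the proof.
\end{proof}

\subsection{Homogeneous functions in dimension three}

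For a map $u$ on a surface, let $\Lambda_-\le\Lambda_+$ be the eigenvalues of the form $\tau\mapsto|\partial_\tau u|^2$. The following lemma involves no stationarity.

\begin{lemma}\label{lem:aniso}
Let $u\in W^{1,2}(\Sp^2,\R^N)$, and suppose that each $\Delta u^j$ is a measure of finite total variation $m_j$. Then, with an absolute constant $C$,
\[
\int_{\Sp^2}\Lambda_-\le C\,(1+\log N)\sum_{j=1}^Nm_j^2 .
\]
\end{lemma}

\begin{proof}
We may assume that all $m_j>0$. Put $\sigma_j=|\Delta u^j|$ and $M^2=\sum m_j^2$. The statement is conformally invariant, so we project stereographically from a point which is not an atom of any $\sigma_j$. For almost every $z\in\R^2$,
\[
\nabla u^j(z)=\frac1{2\pi}\int\frac{z-a}{|z-a|^2}\,d(\Delta u^j)(a),\qquad h_j(z):=\int\frac{d\sigma_j(a)}{|z-a|}<\infty .
\]
Let $h^2=\sum h_j^2$, and let $\angle$ be the angle at $z$ in the triangle $azb$. Differentiate $u$ in the direction perpendicular to $z-b$ and apply the Cauchy--Schwarz inequality. For every $b\ne z$ this gives
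\[
\Lambda_-(z)\le\sum_lh_l(z)\int\frac{\sin^2\angle}{|z-a|}\,d\sigma_l(a).
\]
Average over $b$ with the probability measure $h^{-2}\sum_jh_j\,|z-b|^{-1}d\sigma_j(b)$. The resulting expression is symmetric in $(l,a)$ and $(j,b)$. So at the cost of a factor $2$ we may keep only the pairs with $|z-b|\ge|z-a|$:
\begin{equation}\label{eq:Lambda}
\begin{gathered}
\Lambda_-(z)\le2\sum_l\int\frac{h_l(z)\,\Pi(a,z)}{|z-a|}\,d\sigma_l(a),\\
\Pi(a,z):=\frac1{h(z)^2}\sum_jh_j(z)\int_{|z-b|\ge|z-a|}\frac{\sin^2\angle}{|z-b|}\,d\sigma_j(b)\le1 .
\end{gathered}
\end{equation}

Fix $l$ and $a$, and write $r=|z-a|$. We claim that
\begin{equation}\label{eq:claim}
\int_{\R^2}\frac{h_l(z)\,\Pi(a,z)}r\,dz\le Cm_l\Big(1+\log\frac M{m_l}\Big).
\end{equation}
Split the integral defining $h_l(z)$ into the points $a'$ with $|a'-a|\ge r/2$ and the rest. The first part contributes at most $Cm_l$, because $\Pi\le1$ and
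\[
\int_{|z-a|\le2|a-a'|}\frac{dz}{|z-a||z-a'|}
\]
is an absolute constant. To treat the second part, put
\[
\Theta_j(r)=\int\frac{r\,d\sigma_j(b)}{r+|a-b|},\qquad\Theta=\Big(\sum_j\Theta_j^2\Big)^{1/2}\le M .
\]
The second part of $h_l(z)$ is at most $3r^{-1}\min\{m_l,\Theta(r)\}$, and $h(z)\ge\Theta(r)/r$. If $|z-b|\ge r$, then $r+|a-b|\le3|z-b|$, and therefore
\[
\frac{\sin^2\angle}{|z-b|}\le\frac{|a-b|}{|z-b|^2}\le\frac{9\,|a-b|}{(r+|a-b|)^2}.
\]
The right side has integral $9\Theta_j'(r)$ against $\sigma_j$. Hence
\[
\Pi(a,z)\le9r^2\,\Theta(r)^{-2}\sum_jh_j(z)\Theta_j'(r).
\]
On an annulus $R<r<2R$, the functions $\Theta_j$ and $\Theta_j'$ vary by a bounded factor, and the mean of $h_j$ is at most $C\Theta_j(R)/R$. Since $\sum\Theta_j\Theta_j'=\Theta\Theta'$, summing over dyadic annuli bounds the contribution of the second part by
\[
C\int_0^\infty\min\{m_l,\Theta\}\,\frac{\Theta'}\Theta\,dr\le Cm_l\Big(1+\log\frac M{m_l}\Big).
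\]
This proves \eqref{eq:claim}. The lemma follows from \eqref{eq:Lambda} and the entropy bound $\sum_lm_l^2\log(M^2/m_l^2)\le M^2\log N$.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $f:\R^3\to\QQ$ be nonzero, stationary and homogeneous of degree $\rho>0$. Then $\rho\ge c/(Q^2\log Q)$, with an absolute constant $c>0$.
\end{proposition}

\begin{proof}
We may assume $\rho\le1$. Put $\lambda=\rho(\rho+1)\le2\rho$. All constants below are absolute.

\smallskip
\textbf{Step 1: Reducing the dimension of the range.}
We use an argument of Li \cite{Li80}. Consider the quadratic form $\Gamma(\ell)=\int_{\Sp^2}\sum_i(f_i\cdot\ell)^2$ on $\R^n$. The values of $f$ are orthogonal to its kernel, so we may assume that $\Gamma$ is positive definite. By \eqref{eq:outer}, the function $\sum_i(f_i\cdot\ell)^2$ is subharmonic. By homogeneity, $(f_i\cdot\ell)^2\le C\Gamma(\ell)$ on $\Sp^2$ for all $\ell$, that is, $f_i\cdot\Gamma^{-1}f_i\le C$. Summing over $i$ and integrating gives $n\le CQ$.

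\smallskip
\textbf{Step 2: The Laplacian on the sphere.}
Let $u$ be the restriction of $U$ to $\Sp^2$, and let $D=\int_{\Sp^2}|\nabla u|^2$. The identity $I\equiv\rho$ reads $D=\lambda\int|u|^2$. In particular $D>0$.

Fix a coordinate $\ell$. By Lemma \ref{lem:sub}, $\Delta_{\Sp^2}S_k+\lambda S_k$ is a nonnegative measure, and its mass is $\lambda\int S_k$. So the total variation of $\Delta_{\Sp^2}S_k$ is at most $2\lambda\int|S_k|\le C\lambda\sqrt{Q\,\Gamma(\ell)}$. The same bound holds for each $u_k=S_k-S_{k-1}$. Summing over $k$ and $\ell$, we get
\[
\sum_jm_j^2\le C\lambda^2Q^2\int|u|^2=C\lambda Q^2D .
\]
Lemma \ref{lem:aniso}, with $N=nQ\le CQ^2$, now gives
\begin{equation}\label{eq:minus}
\int_{\Sp^2}\Lambda_-\le C\lambda\,(Q^2\log Q)\,D .
\end{equation}

\smallskip
\textbf{Step 3: Near conformality.}
Let $T_0=|\nabla u|^2\,\mathrm{Id}-2\nabla u\otimes\nabla u$. This tensor on $\Sp^2$ has eigenvalues $\pm(\Lambda_+-\Lambda_-)$. Test \eqref{eq:inner} with $\eta(|x|)X(x/|x|)$, where $X$ is tangent to $\Sp^2$ and $\eta\in C_c^\infty(0,\infty)$. After integrating in the radius, we obtain
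\[
\int_{\Sp^2}\big(T_0:\nabla X+\rho^2|u|^2\operatorname{div}X\big)+\rho(2\rho+1)\int_{\Sp^2}X\cdot\nabla|u|^2=0,
\]
that is, $\int T_0:\nabla X=-\lambda\int X\cdot\nabla|u|^2$.

The operator taking $X$ to the trace-free symmetric part of $\nabla X$ is elliptic. It is onto, since $\Sp^2$ has no nonzero holomorphic quadratic differentials. So every smooth trace-free symmetric $Y$ is the image of some $X$ with $\|X\|_\infty\le C\|X\|_{W^{1,4}}\le C\|Y\|_\infty$. By duality,
\[
\int_{\Sp^2}(\Lambda_+-\Lambda_-)\le C\lambda\int|u||\nabla u|\le C\sqrt\lambda\,D .
\]
Since $|\nabla u|^2=2\Lambda_-+(\Lambda_+-\Lambda_-)$, this and \eqref{eq:minus} give $1\le C\lambda Q^2\log Q+C\sqrt\lambda$. The proposition follows.
\end{proof}

\subsection{The examples}

Let $d\ge1$ and $m=2d+1$, with coordinates $(x_0,z_1,\dots,z_d)\in\R\times\mathbb C^d$. Let $p_1,\dots,p_d\ge7$ be odd and pairwise coprime, and put $P=p_1\cdots p_d$. The group $A=\prod_i\mathbb Z/p_i$ is cyclic. Up to a null set, the hyperplane $\{x_0=0\}$ is tiled by the \emph{cells}
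\[
\mathcal C_a=\Big\{x_0=0,\ \ \frac{2\pi a_i}{p_i}<\arg z_i<\frac{2\pi(a_i+1)}{p_i}\ \text{ for all }i\Big\},\qquad a\in A .
\]
Define $\omega\in A$ by $\omega_i=(p_i-1)/2$. It generates $A$, and so does every element $(\pm\omega_1,\dots,\pm\omega_d)$.

\begin{proposition}\label{prop:ex}
Let $\psi\in W^{1,2}(\Sp^{m-1},[0,1])$ have trace $0$ on $\mathcal C_0$ and trace $1$ on $\mathcal C_\omega$. For $Q=2^{d-1}P$ there is a nonzero stationary $Q$-valued function on $\R^m$ which is homogeneous of a degree $\rho$ with
\[
0<\rho<\frac{4\tan^2(\pi/P)}{|\Sp^{m-1}|}\int_{\Sp^{m-1}}|\nabla\psi|^2 .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: The branched cover.}
A \emph{sheet} is an unordered pair $\{a,a'\}\subset A$ with $a_i'-a_i=\pm\omega_i$ for every $i$. There are $Q$ sheets. They are the edges of $2^{d-1}$ cycles of length $P$ on the vertex set $A$, one for each choice of signs up to a global sign. For $a\in A$, let $\pi_a$ be the involution of the sheets which sends $\{a,a'\}$ to $\{a,2a-a'\}$ and fixes the sheets not containing $a$.

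Let $\mathcal H$ be the space of families $u=(u_s)$, indexed by the sheets, with the following properties. Each $u_s$ is of class $W^{1,2}$ on each of the hemispheres $\{\pm x_0>0\}$, and the traces from the two sides satisfy
\begin{equation}\label{eq:glue}
u_s^+=u_{\pi_as}^-\qquad\text{on }\mathcal C_a .
\end{equation}
The space $\mathcal H$ embeds compactly in $L^2$. So the form $\sum_s\int|\nabla u_s|^2$ has discrete spectrum. Its kernel consists of the families which are constant on each cycle. Let $\lambda$ be its first positive eigenvalue.

To estimate $\lambda$, let $\zeta=e^{2\pi i/P}$. Let $\psi_j$ be the rotated copy of $\psi$ which is $0$ on $\mathcal C_{j\omega}$ and $1$ on $\mathcal C_{(j+1)\omega}$. On the sheet $\{j\omega,(j+1)\omega\}$ take the function $\zeta^j(1+(\zeta-1)\psi_j)$, and on the other cycles take $0$. This complex-valued family satisfies \eqref{eq:glue} and is orthogonal to the kernel. On the chosen cycle its modulus is at least $\cos(\pi/P)$. Since $|\zeta-1|=2\sin(\pi/P)$, we obtain
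\[
\lambda\le\frac{4\tan^2(\pi/P)}{|\Sp^{m-1}|}\int|\nabla\psi|^2 .
\]

\smallskip
\textbf{Step 2: The range-variations.}
Let $u^1,\dots,u^n$ be an $L^2$-orthonormal basis of the real eigenspace of $\lambda$. Define $\rho\in(0,\lambda)$ by $\rho(\rho+m-2)=\lambda$, and put
\[
v_s(x)=|x|^\rho\,(u^1_s,\dots,u^n_s)(x/|x|),\qquad f=\sum_s[\![v_s]\!].
\]
By \eqref{eq:glue}, the traces of $f$ from the two half-spaces agree. So $f$ is locally of class $\mathcal Y_2$.

Call a family $\phi=(\phi_s)$ of $\R^n$-valued functions \emph{admissible} if it has bounded support, is of class $W^{1,2}$ on each half-space, and satisfies \eqref{eq:glue}. Separation of variables gives
\begin{equation}\label{eq:weak}
\sum_s\int Dv_s:D\phi_s=0
\end{equation}
for admissible $\phi$ vanishing near the origin. A point has zero capacity, so \eqref{eq:weak} holds for all admissible $\phi$. For any test field $\Psi(x,y)$, the family $\phi_s=\Psi(x,v_s)$ is admissible. This proves \eqref{eq:outer}.

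\smallskip
\textbf{Step 3: The domain-variations.}
Let $W\subset O(m)$ be the finite group generated by the maps $x_0\mapsto-x_0$, $z_j\mapsto\bar z_j$ and $z_j\mapsto e^{2\pi i/p_j}z_j$. It permutes the cells by maps of the form $a_j\mapsto\pm a_j+b_j$. Hence it permutes the sheets, compatibly with the involutions $\pi_a$. It therefore acts on $\mathcal H$, and acts orthogonally on the eigenspace. Consequently the tensor $T(f)$ is $W$-invariant.

In \eqref{eq:inner} we may thus replace $X$ by its average over $W$, and so assume that $X$ is equivariant. Then its flow $\Phi_t$ preserves the mirror of every reflection in $W$. These mirrors include $\{x_0=0\}$ and hyperplanes containing all the walls of the cells. So $\Phi_t$ preserves both half-spaces and each cell, and $v\circ\Phi_t-v$ is admissible. By \eqref{eq:weak}, the energy of $v\circ\Phi_t$ on a large ball is least at $t=0$. Its derivative at $t=0$ therefore vanishes, which is \eqref{eq:inner}.
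\end{proof}

\begin{remark}
The eigenspace can be replaced by an irreducible $W$-invariant subspace, which has dimension at most $2^d$. Listing the components of the $v_s$ as separate real sheets preserves \eqref{eq:outer} and $T(f)$. So real-valued examples of the same degree exist, with at most $2^dQ$ sheets.
\end{remark}

\subsection{Proof of Theorem \ref{thm:main}}

\emph{Part} (d). Let $\alpha_*$ be the infimum in question. A nonzero homogeneous function of degree $\rho$ is not of class $C^{0,\beta}$ for $\beta>\rho$. So $\alpha(m,Q)\le\alpha_*$.

Now let $0<\beta<\alpha_*$, fix $n$, and suppose that \eqref{eq:linger} fails for some $\varepsilon>0$. Then there are stationary functions for which the intervals $\{\varepsilon\le I\le\beta\}$ are arbitrarily long. By monotonicity, they contain subintervals whose lengths tend to infinity and on which the oscillation of $I$ tends to zero. Rescale at the midpoints of these subintervals and normalize. Lemma \ref{lem:cpt} yields a nonzero homogeneous stationary function of degree in $[\varepsilon,\beta]$, a contradiction. Proposition \ref{prop:decay} now proves (d).

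\smallskip
\emph{Part} (a). For $m=2$, Lemma \ref{lem:key} gives \eqref{eq:linger} with $\beta=1/Q$ and $K=C/\varepsilon^2$. So Proposition \ref{prop:decay} applies.

Let $Q=2$. After subtracting the average, we may assume that $f$ has zero average. We claim that $I(-\infty)\ge1/2$ at every zero of $f$ near which $f$ does not vanish identically. By Theorem A this limit $\rho$ is positive. By Lemma \ref{lem:cpt}, there is a nonzero homogeneous stationary $g$ of degree $\rho$ with zero average. Suppose $\rho<1/2$. For $m=2$ this contradicts Lemma \ref{lem:key}. For $m\ge3$ we use Almgren's dimension reduction, arguing by induction on $m$.

If $g$ has no zero in the simply connected set $\R^m\setminus\{0\}$, then $g=[\![u]\!]+[\![-u]\!]$ there. Here $u$ is harmonic and homogeneous of degree $\rho\in(0,1)$, which is impossible. So $g$ has a zero $y\ne0$. The frequency of $g$ centered at $y$ tends to $\rho$ as $t\to\infty$, so its limit at $-\infty$ lies in $(0,\rho]$. Lemma \ref{lem:cpt} gives a blow-up at $y$, which is independent of the direction $y$ because $g$ is homogeneous. It defines a homogeneous stationary function on $\R^{m-1}$ of degree less than $1/2$, contrary to the induction hypothesis. The claim follows.

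By the claim and \eqref{eq:freq}, we have $E(t)\le e^{t-s}E(s)$ for $t\le s$ on balls centered at zeros. Now let $x\in\U_{1/2}$ be at distance $\delta$ from the zero set. For $\delta\le r\le1/8$, the ball $\U_r(x)$ lies in a ball of radius $2r$ centered at a zero. Hence
\[
r^{2-m}Dir(f;\U_r(x))\le Cr\,Dir(f;\U_1).
\]
On the ball of radius $\min\{\delta,1/8\}$ about $x$, the function $f$ is a sum of two harmonic sheets. So the same bound holds for all smaller $r$, and Morrey's lemma gives \eqref{eq:holder} with $\beta=1/2$.

\smallskip
\emph{Parts} (b) \emph{and} (c). The lower bound in (b) follows from (d) and Proposition \ref{prop:lower}. For the upper bounds we apply Proposition \ref{prop:ex}.

First let $d=1$ and let $P\ge7$ be odd. The cells $\mathcal C_0$ and $\mathcal C_\omega$ meet $\Sp^2$ in two arcs of the equator. The arcs have length $2\pi/P$, and the gaps between them have lengths $\pi-3\pi/P$ and $\pi-\pi/P$. A M\"obius transformation takes the arcs to $[-1,0]$ and $[R,\infty]$, where
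\[
R=\frac{\cos(3\pi/2P)\cos(\pi/2P)}{\sin^2(\pi/P)}\ge\max\{4,\,cP^2\}.
\]
The complement of these intervals is the Teichm\"uller annulus, whose modulus is at least $\frac1{2\pi}\log(16R)$ \cite[Chapter 4]{Ah73}. So we can choose $\psi$ with $\int|\nabla\psi|^2\le2\pi/\log(16R)$, and then
\[
\alpha(3,P)\le\rho<\frac{2\tan^2(\pi/P)}{\log(16R)}\le\frac C{P^2\log P}.
\]
For $P\ge7$ we have $\tan^2(\pi/P)<12/P^2$ and $\log(16R)>4$. Hence also
\[
\alpha(3,P)<\frac6{P^2}<\frac1{P+1}.
\]
Given $Q\ge7$, take the odd number $P\in\{Q-1,Q\}$. The monotonicity of $\alpha$ in $m$ and $Q$ gives the upper bound in (b) and the first assertion of (c). For $Q<7$, the upper bound in (b) follows from $\alpha\le1/Q$.

Finally let $d\ge2$. For an integer $p\ge7$, Bertrand's postulate gives primes $p_i\in(2^{i-1}p,2^ip]$. Points of $\mathcal C_0$ and of $\mathcal C_\omega$ have nonpositive inner product. So on the sphere we may take
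\[
\psi=\big(1-p\operatorname{dist}(\,\cdot\,,\mathcal C_\omega\cap\Sp^{2d})\big)_+ .
\]
This function is supported within distance $C/p$ of a great sphere of dimension $d-1$ in $\Sp^{2d}$. Therefore $\int|\nabla\psi|^2\le C(d)\,p^{2}p^{-(d+1)}$. Since $P\ge p^d$, Proposition \ref{prop:ex} gives an example with at most $C(d)p^d$ sheets and degree at most $C(d)p^{1-3d}$. For large $Q$, we choose $p$ to be the integer part of a small multiple of $Q^{1/d}$. By monotonicity, $\alpha(m,Q)\le C(d)Q^{-3+1/d}$ for all $m\ge2d+1$. The remaining values of $Q$ are absorbed in the constant. \qed

\begin{thebibliography}{99}

\bibitem{Ah73} L. V. Ahlfors, \emph{Conformal Invariants: Topics in Geometric Function Theory}, McGraw-Hill, New York, 1973.

\bibitem{Alm00} F. J. Almgren, Jr., \emph{Almgren's Big Regularity Paper}, World Scientific, River Edge, NJ, 2000.

\bibitem{BDW15} P. Bouafia, T. De Pauw and C. Wang, \emph{Multiple valued maps into a separable Hilbert space that almost minimize their $p$ Dirichlet energy or are squeeze and squash stationary}, Calc. Var. Partial Differential Equations \textbf{54} (2015).

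\bibitem{DS11} C. De Lellis and E. Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. \textbf{211} (2011), no. 991.

\bibitem{HS24} J. Hirsch and L. Spolaor, \emph{Interior regularity for two-dimensional stationary $Q$-valued maps}, Arch. Ration. Mech. Anal. \textbf{248} (2024). Statements are numbered as in arXiv:2211.09052.

\bibitem{Kj63} B. Kjellberg, \emph{A theorem on the minimum modulus of entire functions}, Math. Scand. \textbf{12} (1963).

\bibitem{Lee26} S. Lee, \emph{Interior regularity for Dir-stationary multi-valued maps}, preprint (2026), arXiv:2612.14962.

\bibitem{Li80} P. Li, \emph{On the Sobolev constant and the $p$-spectrum of a compact Riemannian manifold}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{13} (1980).

\bibitem{Lin14} C.-C. Lin, \emph{Interior continuity of two-dimensional weakly stationary-harmonic multiple-valued functions}, J. Geom. Anal. \textbf{24} (2014); arXiv:1108.0233.

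\bibitem{Luc26} M. Luchese, \emph{$C^{1,\alpha}$ regularity of $W^{2,2}$ $Q$-valued maps with small Laplacian}, preprint (2026), arXiv:2611.17317.

\bibitem{Pa79} R. S. Palais, \emph{The principle of symmetric criticality}, Comm. Math. Phys. \textbf{69} (1979).

\bibitem{TW20} C. H. Taubes and Y. Wu, \emph{Examples of singularity models for $\mathbb Z/2$ harmonic 1-forms and spinors in dimension 3}, arXiv:2001.00227.

\end{thebibliography}

\end{document}
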